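\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Correct solvability independent of $p$]
{Criteria for correct solvability in $L_p$ to be independent of $p$:\\
Sturm--Liouville equations on the line, on manifolds and on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The subject of this paper is the equation
$$-(r(x)y'(x))'+q(x)y(x)=f(x),\quad x\in\R,$$
and its analogues on manifolds and groups. For $q\ge0$, Chernyavskaya and Shuster showed that it is correctly solvable either in every $L_p$, $1<p<\infty$, or in none. We determine exactly when this alternative holds for bounded $q$ of arbitrary sign. On the line we obtain an explicit criterion, assuming only $r>0$ and $1/r\in L_1^{\rm loc}$. On a complete manifold with Ricci curvature bounded below, the criterion is uniformly subexponential volume growth; this is the converse of a theorem of Sturm. On a finitely generated group, it is subexponential growth for equations of finite range, and polynomial growth for equations with summable coefficients. Consequently, a finitely generated group satisfies Wiener's lemma, or has a symmetric group algebra, if and only if it has polynomial growth.
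\end{abstract}

\maketitle

\section{Introduction}

We start from the equation
\begin{equation}\label{1.1}
-(r(x)y'(x))'+q(x)y(x)=f(x),\quad x\in\R,
\end{equation}
with real coefficients satisfying
\begin{equation}\label{1.2}
r>0,\qquad 1/r\in L_1^{\rm loc}(\R),\qquad q\in L_\infty(\R).
\end{equation}
A solution is a function $y$ for which $y$ and $ry'$ are locally absolutely continuous and \eqref{1.1} is true almost everywhere. The equation is \emph{correctly solvable} in $L_p$ when
\begin{enumerate}
\item[I)] each $f\in L_p$ admits exactly one solution $y\in L_p$;
\item[II)] $\|y\|_p\le c(p)\|f\|_p$, with $c(p)$ independent of $f$.
\end{enumerate}
Equivalently, the maximal operator $H_p$ defined by the left side of \eqref{1.1} has a bounded inverse.

For $q\ge0$, under a mild divergence condition, Chernyavskaya and Shuster \cite[Theorem 1.8]{CS} found a criterion for I)--II). It does not involve $p$, so the equation is correctly solvable either for all $p\in(1,\infty)$ or for none. This alternative reduces the whole $L_p$ problem to the spectrum of one self-adjoint operator. It can fail when $q$ changes sign (Example~\ref{ex1}). Let us say that an equation has \emph{property $A(p)$} if its correct solvability in $L_p$ is equivalent to its correct solvability in $L_2$. Our problem is to find the exact conditions for $A(p)$.

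The same problem has a long history in several variables and for difference equations. Property $A(p)$ was proved by Hempel and Voigt \cite{HV} for Schr\"odinger operators in $\R^n$, and by Sturm \cite{St1} on manifolds of uniformly subexponential growth. It fails on hyperbolic spaces \cite{DST}, and under certain strong hypotheses of exponential growth \cite{St1}. On groups it is closely tied to Wiener's lemma and to the symmetry of the group algebra \cite{Ba}. These hold for groups of polynomial growth \cite{Lu,Lo}, and for finitely supported elements subexponential growth suffices \cite{Hu}. Symmetry is known to fail for groups containing a free semigroup on two generators \cite{Je}, for some locally finite groups \cite{FRW}, for groups with a generating set of very fast growth \cite{Pa}, and for all nonamenable groups \cite{SW}. Whether the classical growth conditions are necessary has, to my knowledge, remained open. We prove that they are.

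We begin with the line. Let $d_1(x)$, $d_2(x)$ be the positive roots of
$$d\int_{x-d}^x\frac{dt}{r(t)}=1,\qquad d\int_x^{x+d}\frac{dt}{r(t)}=1,$$
and put $h=1/(d_1+d_2)$. This is the Otelbaev function of \cite{CS} for the pair $(r,1)$. Cut $\R$ into segments $\Delta_n=[x_n,x_{n+1}]$, $n\in\Z$, with $\int_{\Delta_n}dt/(rh)=1$, and set
$$h_n=h(x_n),\qquad B_n=h_n|\Delta_n|.$$

\begin{thm}\label{T1}
Let $r$ satisfy \eqref{1.2}, and let $p\in(1,\infty)$, $p\ne2$. Equation \eqref{1.1} has property $A(p)$ for every real $q\in L_\infty$ if and only if
\begin{equation}\label{1.3}
\lim_{\ell\to\infty}\ \liminf_{k\to\infty}\ \frac1{\ell\,|I_k|}\sum_{n\in I_k}B_n\Big|\log\frac{h_{n+\ell}}{h_n}\Big|=0
\end{equation}
for every sequence of finite intervals $I_k\subset\Z$ with $|I_k|\to\infty$.
\end{thm}

Next, let $M$ be a connected complete Riemannian manifold with distance $d$, and let $\mu$ be a measure with smooth positive density. Write $V(x,R)=\mu(B(x,R))$ and $V(x)=V(x,1)$. We assume local doubling and a local Poincar\'e inequality: for each $R_0$ there is $c$ such that
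\begin{equation}\label{1.4}
V(x,2R)\le cV(x,R),\qquad
\int_B|\phi-\phi_B|^2d\mu\le cR^2\int_B|\nabla\phi|^2d\mu
\end{equation}
for all balls $B=B(x,R)$ with $R\le R_0$, where $\phi_B$ is the mean of $\phi$ over $B$. Consider the equation
\begin{equation}\label{1.5}
-\operatorname{div}_\mu(r\nabla y)+qy=f\quad\text{on }M,
\end{equation}
where $r$ is measurable and lies between two positive constants. Let $\mathcal L$ be the self-adjoint operator of the form $\int r|\nabla y|^2d\mu$, and let $-\mathcal L_p$ generate its heat semigroup in $L_p(\mu)$. Correct solvability of \eqref{1.5} means that $H_p=\mathcal L_p+q$ has a bounded inverse. Put
$$\beta=\limsup_{R\to\infty}\frac1R\sup_{x\in M}\log\frac{V(x,R)}{V(x)}.$$
The equality $\beta=0$ is Sturm's condition of uniformly subexponential growth.

\begin{thm}\label{T2}
Let \eqref{1.4} hold, and let $p\in[1,\infty)$, $p\ne2$. Equation \eqref{1.5} has property $A(p)$ for every real $q\in L_\infty(M)$ if and only if $\beta=0$.
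\end{thm}

For the Riemannian volume, \eqref{1.4} holds whenever the Ricci curvature is bounded below \cite{SC}. This gives the converse of Sturm's theorem.

\begin{cor}\label{C1}
On a connected complete manifold with Ricci curvature bounded below, the $L_p$-spectrum of $-\Delta+q$ is independent of $p$ for all bounded real $q$ if and only if the volume grows uniformly subexponentially.
\end{cor}

The potential constructed in Theorem~\ref{T2} need not respect the symmetries of $M$. Our last theorem concerns equations invariant under a group $\Gamma$:
\begin{equation}\label{1.6}
\sum_{g\in\Gamma}r(g)\big[y(x)-y(g^{-1}x)\big]+qy(x)=f(x),\quad x\in\Gamma.
\end{equation}
Here $r\in\ell_1(\Gamma)$, $r(g^{-1})=\overline{r(g)}$ and $q\in\R$. The left side is the convolution $a*y$ with a self-adjoint element $a$ of the algebra $\ell_1(\Gamma)$, and every such $a$ occurs. For a finite symmetric generating set $S\ni1$, the growth of $\Gamma$ is \emph{subexponential} if $|S^n|^{1/n}\to1$, and \emph{polynomial} if $|S^n|\le cn^c$. The following is the main result of the paper.

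\begin{thm}\label{T3}
Let $\Gamma$ be finitely generated, and let $p\in[1,\infty)$, $p\ne2$.
\begin{enumerate}
\item[a)] Equation \eqref{1.6} has property $A(p)$ for all finitely supported $r$ and all $q$ if and only if $\Gamma$ has subexponential growth.
\item[b)] Equation \eqref{1.6} has property $A(p)$ for all $r\in\ell_1(\Gamma)$ and all $q$ if and only if $\Gamma$ has polynomial growth.
\end{enumerate}
\end{thm}

A group is called \emph{ICC} if it is nontrivial and all its conjugacy classes other than $\{1\}$ are infinite.

\begin{cor}\label{C2}
For a finitely generated group $\Gamma$ the following are equivalent:
\begin{enumerate}
\item[1)] (Wiener's lemma) each $a\in\ell_1(\Gamma)$ which is invertible as an operator in $\ell_2(\Gamma)$ is invertible in $\ell_1(\Gamma)$;
\item[2)] $\ell_1(\Gamma)$ is symmetric, that is, its self-adjoint elements have real spectrum;
\item[3)] $\Gamma$ has polynomial growth.
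\end{enumerate}
All finitely supported self-adjoint elements have real spectrum in $\ell_1(\Gamma)$ if and only if $\Gamma$ has subexponential growth. Finally, if $\Gamma$ is any discrete group with an ICC quotient, then $\ell_1(\Gamma)$ is not symmetric.
\end{cor}

\begin{remark}
Sufficiency in Theorem~\ref{T2} is essentially Sturm's theorem, and sufficiency in Theorem~\ref{T3} is known (Theorem~\ref{P4}). The new assertions are the necessity parts, and Theorem~\ref{T1}. All the counterexamples we construct are positive definite in $L_2$.
\end{remark}

\begin{remark}
Several tools are borrowed. We use the Davies--Harrell representation as developed in \cite{CS99,CS}, Combes--Thomas conjugation, and Moser's logarithmic estimate. On groups we use Rudin--Shapiro polynomials \cite{Ru}, averaging over phases in the manner of Herman \cite{He}, and the switching elements of Frisch, Hartman, Tamuz and Vahidi Ferdowsi \cite{FHTV}. The recursive pattern in Lemma~\ref{L6} is that of Kakutani's weighted shift. The interpolation step in the proof of Corollary~\ref{C2} follows an idea of Samei and Wiersma \cite{SW}.
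\end{remark}

Known facts are collected in \S2, the proofs occupy \S3, and \S4 contains examples.

\section{Preliminaries}

The letter $c$ denotes positive constants whose value may change, and $a\asymp b$ means $c^{-1}a\le b\le ca$. We write $p'=p/(p-1)$.

\begin{lem}[\cite{CS99}; {\cite[\S\S1--2, Theorem 4.1]{CS}}]\label{P1}
Let \eqref{1.2} hold and $\inf q>0$. Then \eqref{1.1} is correctly solvable in each $L_p$, $1<p<\infty$. The inverse has a positive symmetric kernel $G$, independent of $p$, and $\int G(x,t)q(t)\,dt\le1$. For $q\equiv1$,
$$G(x,t)=\sqrt{\rho(x)\rho(t)}\,e^{-|s(x)-s(t)|/2},\qquad s(x)=\int_0^x\frac{dt}{r\rho},\qquad \frac h2\le\rho\le2h.$$
The function $s$ maps $\R$ onto $\R$. The function $\sqrt\rho\,e^{s/2}$ is nondecreasing and $\sqrt\rho\,e^{-s/2}$ is nonincreasing; hence $|\log\rho(x)-\log\rho(t)|\le|s(x)-s(t)|$.
\end{lem}

The \emph{hull} of a bounded sequence $\omega:\Z\to\R^m$ is the closure of its shifts in the product topology. The \emph{empirical measure} on an interval $I\subset\Z$ is the uniform distribution on the shifts of $\omega$ by elements of $I$. The next lemma is standard ergodic theory (see \cite{Fu}).

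\begin{lem}\label{P2}
Every ergodic shift-invariant probability $\PP$ on the hull is a weak limit of empirical measures on intervals $I_k$ with $|I_k|\to\infty$. For a continuous real function $F$ on the hull,
$$\lim_{L\to\infty}\ \sup_k\frac1L\sum_{n=k}^{k+L-1}F(\omega_{\cdot+n})=\max_{\PP\ {\rm ergodic}}\E F.$$
\end{lem}

\begin{thm}[{\cite[Ch.~5]{SC}, \cite{St2}}]\label{P3}
Let \eqref{1.4} hold. Then $V(x,\lambda R)\le ce^{c\lambda}V(x,R)$ for $R\le1\le\lambda$, and unit balls with $1$-separated centres have bounded overlap. The heat kernel $k_\tau$ of $\mathcal L$ is positive and continuous, and
\begin{align}
k_\tau(x,t)&\le cV(x,\sqrt\tau)^{-1}e^{-d(x,t)^2/(c\tau)},&&0<\tau\le1,\label{2.1}\\
k_\tau(x,t)&\ge c^{-1}V(x)^{-1},&&\tfrac12\le\tau\le1,\ d(x,t)\le2.\label{2.2}
\end{align}
\end{thm}

For $a\in\ell_1(\Gamma)$, let $\|a\|_p$ be its norm as a function. Let $\|a\|_{p\to p}$ and $\spr_p(a)$ be the norm and the spectral radius of the operator $y\mapsto a*y$ in $\ell_p(\Gamma)$. Note that $\|a\|_p\le\|a\|_{p\to p}$. Products and powers are convolutions, and group elements are identified with point masses.

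\begin{thm}[\cite{Hu,Lu,Lo,Ba}]\label{P4}
Let $\Gamma$ be finitely generated, and let $a\in\ell_1(\Gamma)$ be invertible in $\ell_2(\Gamma)$. Then $a^{-1}\in\ell_1(\Gamma)$ if $\Gamma$ has polynomial growth. The same is true if $\Gamma$ has subexponential growth and $a$ is finitely supported.
\end{thm}

\begin{thm}[\cite{DM,Mc,Ne}; see also \cite{FHTV}]\label{P5}
A finitely generated group without ICC quotients is virtually nilpotent, and therefore has polynomial growth. No group is a finite union of cosets of subgroups of infinite index.
\end{thm}

\begin{lem}\label{P6}
Let $\E$ denote the average over $m\times m$ matrices $Z$ whose entries are independent and uniformly distributed on the unit circle. Then $\E\|Z\|\le c\sqrt m$. If $P$ is a nonzero polynomial in the entries with integer coefficients, then $\E\log|P(Z)|\ge0$.
\end{lem}

For the first assertion see \cite[\S4.4]{Ve}. The second is Jensen's formula, applied to one variable at a time.

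\section{Proofs}

\begin{lem}\label{L1}
Let $H_p$, $H_2$ be closed operators in $L_p$, $L_2$, with $H_2$ self-adjoint. Suppose that for some $K>1$ the inverses of $H_p+K$ and $H_2+K$ exist and agree on $L_p\cap L_2$; call them $T$. Put $\mathcal R(z)=(H_2-z)^{-1}$.
\begin{enumerate}
\item[a)] If $\mathcal R(z)$ is bounded in the $L_p$-norm for all $z\notin\sigma(H_2)$, then $\sigma(H_p)=\sigma(H_2)$.
\item[b)] Suppose that $T$ preserves positivity, $H_2\ge0$, and $\mathcal R(-\delta)$ is unbounded in the $L_p$-norm for some $\delta\in(0,1]$. Then there is $\delta'>0$ such that $H_2+\delta'$ is invertible and $H_p+\delta'$ is not.
\end{enumerate}
\end{lem}

\begin{proof}
a) The resolvent identity extends to $L_p$ and shows that $1+(K+z)\mathcal R(z)$ inverts $1-(K+z)T$. Hence $\mathcal R(z)$ inverts $H_p-z$, and $\sigma(H_p)\subset\sigma(H_2)$. If $\lambda\in\R\setminus\sigma(H_p)$, then $\mathcal R(\lambda\pm i\varepsilon)$ stay bounded in $L_p$ as $\varepsilon\to0$. By duality and interpolation they stay bounded in $L_2$, so $\lambda\notin\sigma(H_2)$.

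b) In $L_2$ we have $\mathcal R(-\delta)=\sum_{j\ge0}(K-\delta)^jT^{j+1}$. The spectral radius $\tau$ of $T$ in $L_p$ is therefore at least $1/(K-\delta)$. Since $T$ preserves positivity, $\tau$ belongs to its spectrum. Take $\delta'=K-1/\tau\ge\delta$.
\end{proof}

The operators of \eqref{1.1}, \eqref{1.5} and \eqref{1.6} satisfy the opening hypothesis of the lemma for large $K$. For the first two, $T$ preserves positivity.

\subsection*{The line}
Regard $\rho$, $q$ and $\nu=r\rho^2$ as functions of $s$, so that $\nu\,ds=\rho\,dx$. Put $s_n=s(x_n)$, and write $\Delta_n$ also for $[s_n,s_{n+1}]$. By Lemma~\ref{P1}, $\rho\asymp h_n$ on $\Delta_n$, and
\begin{equation}\label{3.1}
\tfrac12\le s_{n+1}-s_n\le2,\quad \int_{\Delta_n}\nu\,ds\asymp B_n\le c,\quad \Big|\log\frac{h_m}{h_n}\Big|\le|s_m-s_n|+\log4.
\end{equation}
The substitution $y=\sqrt\rho\,w$ maps $L_2(dx)$ isometrically onto $L_2(\nu\,ds)$. It turns the kernel $G$ for $q\equiv1$ into $e^{-|s-s'|/2}$, the Green function of $-w''+w/4$. Thus $H_2-z$ becomes the operator of the form
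$$\int(|w'|^2+Q|w|^2)\,ds,\qquad Q=\tfrac14+(q-1-z)\nu,\qquad w\in H^1(\R).$$
By \eqref{3.1}, $Q$ is uniformly locally integrable. Hence, for a solution of $w''=Qw$, the quantity $|w(s)|+|w'(s)|$ is comparable to $\max_{|t-s|\le2}|w(t)|$ and varies by a bounded factor on each $\Delta_n$. Positive solutions on $\R$ satisfy $|w'|\le cw$.

For $z\notin\sigma(H_2)$ the form defines an isomorphism $H^1\to H^{-1}$. Its Green function is symmetric and equals $g(s,s')=w_+(s)w_-(s')$ for $s\ge s'$. Here $w_\pm$ are solutions lying in $H^1$ near $\pm\infty$, whose Wronskian has modulus $1$. The isometry $f\mapsto\rho^{-1/p}f$ of $L_p(dx)$ onto $L_p(\nu\,ds)$ transforms $\mathcal R(z)$ into the operator with kernel
\begin{equation}\label{3.2}
\big(\rho(s)/\rho(s')\big)^\theta g(s,s'),\qquad\theta=\tfrac12-\tfrac1p,
\end{equation}
with respect to $\nu\,ds'$. Put $\xi_n=\log(h_{n+1}/h_n)$. We use the same letters for a sequence and for the coordinate functions on its hull.

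\begin{lem}\label{L2}
Let $(\zeta_n)$ be any bounded real sequence. Condition \eqref{1.3} holds for all $(I_k)$ if and only if $\E B_0\cdot\E\xi_0=0$ for every ergodic $\PP$ on the hull of $(B_n,\xi_n,\zeta_n)$.
\end{lem}

\begin{proof}
For ergodic $\PP$, Birkhoff's theorem gives
$$\ell^{-1}\,\E\big(B_0\,|\xi_0+\dots+\xi_{\ell-1}|\big)\to\E B_0\,|\E\xi_0|\qquad(\ell\to\infty).$$
By Lemma~\ref{P2}, condition \eqref{1.3} forces this limit to vanish. Conversely, if it vanishes for all ergodic $\PP$, then by ergodic decomposition the left side tends to zero for all invariant $\PP$. Along a subsequence, the empirical measures on any given $I_k$ converge to an invariant measure. This proves \eqref{1.3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}] Necessity.

Suppose that \eqref{1.3} fails. Choose an ergodic $\PP$ and $\kappa>0$ with $b=|\E\xi_0|>0$ and $\PP(B_0>\kappa)>0$, and let $I_k$ be as in Lemma~\ref{P2}. Call $n$ \emph{heavy} if $B_n>\kappa$. Put
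$$\phi=\sum_{n\text{ heavy}}B_n^{-1}1_{\Delta_n},\qquad \psi(s)=\int e^{-|s-s'|/2}\phi(s')\nu(s')\,ds',\qquad q=1-\frac\phi\psi.$$
By \eqref{3.1}, $\psi\le c$. Also $\psi\ge c^{-1}e^{-D}$ on $\Delta_n$ whenever $n$ is within distance $D$ of a heavy index. In particular, $q$ is bounded. The positive function $\psi$ solves $w''=Qw$ for $z=0$, and so $H_2\ge0$.

Let $z=-\delta$, $0<\delta\le1$. The constants $c$ below do not depend on $\delta$, $\varepsilon$, $D$ or $k$. The series in the proof of Lemma~\ref{L1} shows that $g>0$, so we may take $w_\pm>0$. Then $|w_\pm'|\le cw_\pm$, whence $g(s,s)\ge c^{-1}$. The function $\chi=\log(w_+/\psi)$ satisfies $|\chi'|\le c$ and
$$(\psi^2\chi')'+\psi^2\chi'^2=\delta\nu\psi^2.$$
Integrating over $J=\bigcup_{n\in I_k}\Delta_n$, with $N=|I_k|$, gives $\int_J\psi^2\chi'^2\le c(\delta N+1)$.

Fix $\varepsilon>0$. By ergodicity there is $D$ such that the open event $\max_{|n|\le D}B_n>\kappa$ has probability greater than $1-\varepsilon$. For large $k$, all but $\varepsilon N$ indices of $I_k$ are then within distance $D$ of a heavy index. With $\delta=\varepsilon^2e^{-2D}$ we obtain, for large $k$,
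$$\int_J|\chi'|\le c\varepsilon N+ce^D(\delta N^2+N)^{1/2}\le c\varepsilon N.$$
Let $i$ and $j$ be the first and last heavy indices in $I_k$. They lie within $\varepsilon N+2D+1$ of its ends. Hence, for large $k$,
$$|\log(h_j/h_i)|\ge(b-c\varepsilon)N,\qquad g\ge e^{-c\varepsilon N}\ \text{ on }\Delta_i\times\Delta_j.$$
Both segments have $\nu\,ds$-measure at least $\kappa/c$. Test \eqref{3.2} on their indicators, in whichever order makes the first factor large. This gives
$$\|\mathcal R(-\delta)\|_{p\to p}\ge c^{-1}\exp\big((|\theta|b-c\varepsilon)N\big).$$
For small $\varepsilon$ the right side tends to infinity with $k$. By Lemma~\ref{L1}b), property $A(p)$ fails for some potential $q+\delta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}] Sufficiency.

Let $z\notin\sigma(H_2)$. If $\phi$ is bounded and $|\phi'|\le\gamma$, conjugation by $e^\phi$ changes the isomorphism $H^1\to H^{-1}$ by $O(\gamma)$ in norm. Hence $|g(s,s')|\le ce^{-\gamma|s-s'|}$ for some $\gamma>0$. Put $N_\pm=|w_\pm|+|w_\pm'|$. Then $N_+(s)N_-(s')\le ce^{-\gamma(s-s')}$ for $s\ge s'$, while the Wronskian gives $N_+N_-\ge1$. Therefore
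\begin{equation}\label{3.3}
|g(s,s')|\le c\,\frac{N_+(s)}{N_+(s')}\le ce^{-\gamma(s-s')},\qquad s\ge s'.
\end{equation}
Let $\zeta_n=\log(N_+(s_{n+1})/N_+(s_n))$, a bounded sequence. We claim that
\begin{equation}\label{3.4}
\E(\zeta_0\pm\theta\xi_0)<0
\end{equation}
for every ergodic $\PP$ on the hull of $(B_n,\xi_n,\zeta_n)$. By \eqref{3.3}, $\E\zeta_0\le-\gamma/2$, which proves the claim if $\E\xi_0=0$.

Otherwise, by Lemma~\ref{L2}, almost every point of the hull has all $B_n=0$. Such a point is a limit of shifts by some $n_k$, and $\nu(s_{n_k}+\cdot)\to0$ in $L_1^{\rm loc}$. Along a subsequence, $w_+(s_{n_k}+\cdot)/N_+(s_{n_k})$ converges locally in $C^1$ to a nonzero solution of $w''=w/4$. By \eqref{3.3} this solution is bounded on the right, so it is a multiple of $e^{-s/2}$. Thus, at this point of the hull,
$$\sum_{n=0}^{\ell-1}\zeta_n=-\frac S2,\qquad\Big|\sum_{n=0}^{\ell-1}\xi_n\Big|\le S+\log4,$$
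where $S\ge\ell/2$ is a limit point of $s_{n_k+\ell}-s_{n_k}$. Since $|\theta|<1/2$, taking expectations and letting $\ell\to\infty$ proves \eqref{3.4}.

Lemma~\ref{P2} now gives $\sum_{n=k}^{k+L-1}(\zeta_n\pm\theta\xi_n)\le c-\varepsilon L$ for some $\varepsilon>0$ and all $k,L$. By \eqref{3.3} and \eqref{3.1}, the kernel \eqref{3.2} is at most $ce^{-\varepsilon|s-s'|/2}$ in modulus. By Schur's test it is bounded in $L_p(\nu\,ds)$, and Lemma~\ref{L1}a) applies.
\end{proof}

\subsection*{Manifolds}
By Theorem~\ref{P3}, $\beta<\infty$. We first show that exponential growth can be found arbitrarily far away.

\begin{lem}\label{L3}
If $\beta>0$, then for all large $R$ the set of $x$ with $V(x,R)>e^{\beta R/2}V(x)$ is unbounded.
\end{lem}

\begin{proof}
Suppose that the set is bounded, and put $A=e^{\beta R/2}$. Let $\{t_i\}$ be a maximal $1$-separated set. For $S\ge3$, the balls $B(t_i,R)$ with $t_i\in B(x,S-1)$ cover $B(x,S+R-3)$. All but finitely many $t_i$ satisfy $V(t_i,R)\le AV(t_i)$. Bounded overlap gives
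$$V(x,S+R-3)\le c_0AV(x,S)+C,$$
where $c_0\ge2$ does not depend on $R$, and $C$ does not depend on $x,S$. The term $C$ is needed only if $B(x,S)$ contains one of the exceptional unit balls. Enlarging $C$, we may assume that $V(x,S)\ge1/C$ in that case.

Put $V_j=V(x,3+j(R-3))$, and let $j_0\le\infty$ be the first index with $V_j\ge1/C$. Then $V_{j+1}\le c_0AV_j$ for $j<j_0$, and $V_{j+1}\le c_0AV_j+C^2V_{j_0}$ for $j\ge j_0$. Hence $V_j\le(1+C^2)(c_0A)^jV_0$ for all $j$ and $x$. It follows that $\beta(R-3)\le\log c_0+\beta R/2$, which is false for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}] Necessity.

Let $\beta>0$. We construct the potential from a positive solution whose square is spread along geodesics. Put $e_a(x)=V(a)^{-1}e^{-\Lambda d(x,a)}$, with $\Lambda$ so large that $\int e_a(x)e^{d(x,a)}d\mu(x)\le c$ for all $a\in M$.

Given $o\in M$ and an integer $R$, take a maximal $1$-separated set $\{t_i\}$ in $B(o,R)$, and put
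$$W=\sum_iV(t_i)\ge V(o,R),\qquad\pi_i=V(t_i)/W.$$
On a minimizing geodesic choose points $a_{i0}=o,\dots,a_{iR}=t_i$, with consecutive distances at most $1$. Define
$$\Phi_{o,R}=\sum_i\pi_i\sum_{j=0}^Re_{a_{ij}}.$$
Then $\int\Phi_{o,R}\,d\mu\le cR$, and $\Phi_{o,R}\ge(cW)^{-1}$ on every $B(t_i,1)$. For fixed $R$, the integral of $\Phi_{o,R}$ over any bounded set tends to zero as $o\to\infty$.

Take large integers $R_k\ge2R_{k-1}$. By Lemma~\ref{L3} we can choose $o_k$ successively so that $V(o_k,R_k)>e^{\beta R_k/2}V(o_k)$, and so that $\Phi_{o_k,R_k}$ has integral at most $2^{-k}$ over each $U_j=B(o_j,2R_j+2)$, $j<k$. The sum $\Phi=\sum_k\Phi_{o_k,R_k}$ satisfies
\begin{equation}\label{3.5}
\int_{U_k}\Phi\,d\mu\le cR_k,\qquad\Phi(t)\le e^{\Lambda d(x,t)}\Phi(x).
\end{equation}
By \eqref{2.1} and the semigroup property, $e^{-\tau\mathcal L}\sqrt\Phi\le c^{1+\tau}\sqrt\Phi$. Together with \eqref{2.2}, this shows that for large $\lambda$
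$$\psi=\int_0^\infty e^{-\lambda\tau}e^{-\tau\mathcal L}\sqrt\Phi\,d\tau\asymp\sqrt\Phi.$$
The function $\psi$ is a locally bounded increasing limit of the functions $(\mathcal L+\lambda)^{-1}(1_{B(o_1,n)}\sqrt\Phi)$. By Caccioppoli's inequality, it is a weak $W^{1,2}_{\rm loc}$ solution of $(\mathcal L+\lambda)\psi=\sqrt\Phi$. Put $q=\lambda-\sqrt\Phi/\psi$. This potential is bounded and $(\mathcal L+q)\psi=0$. Testing the last equation with $\phi^2/\psi$, for real $\phi\in C_0^\infty$, shows that $H_2\ge0$.

The operator $\mathcal R(-\delta)$ has the same norm in $L_p$ and $L_{p'}$. By Lemma~\ref{L1}b), it is therefore enough to prove that for $1\le p<2$ it is unbounded when $\delta$ is small. Fix $k$, drop this index, and put
$$f=1_{B(o,1)},\qquad y=\mathcal R(-\delta)f,\qquad\chi=\log(y/\psi).$$
The constants below do not depend on $k$ or on $\delta\in(0,1]$. We have $e^{-\tau H_2}f\ge e^{-\tau\|q\|_\infty}e^{-\tau\mathcal L}f$. So $y$ is locally bounded away from zero, and $y\ge c^{-1}$ on $B(o,1)$.

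Let $0\le\eta\le1$ equal $1$ on $B(o,R+2)$, vanish outside $U$, and satisfy $|\nabla\eta|\le1/R$. Test the equation for $y$ with $\eta^2\psi^2/y$, test the equation for $\psi$ with $\eta^2\psi$, and subtract. Since $f\ge0$, the result is
$$\int r\eta^2\psi^2|\nabla\chi|^2d\mu\le\delta\int\eta^2\psi^2d\mu+2\int r\psi^2\eta\,\nabla\eta\cdot\nabla\chi\,d\mu.$$
By Cauchy's inequality and \eqref{3.5},
\begin{equation}\label{3.6}
\int_{B(o,R+2)}\Phi|\nabla\chi|^2d\mu\le c(\delta R+1/R).
\end{equation}
Let $\bar\chi(a)$ be the mean of $\chi$ over $B(a,1)$. If $d(a,a')\le1$, then \eqref{1.4} gives
$$|\bar\chi(a)-\bar\chi(a')|^2\le c\int_{B(a,2)}e_a|\nabla\chi|^2d\mu.$$
Sum along the geodesics, and use the Cauchy--Schwarz inequality and \eqref{3.6}:
\begin{equation}\label{3.7}
\sum_i\pi_i|\bar\chi(t_i)-\bar\chi(o)|\le c\sqrt\delta\,R+c.
\end{equation}
By Jensen's inequality and \eqref{3.5}, $\bar\chi(o)\ge\frac12\log(V(o)/R)-c$. On the balls $B(t_i,1)$ we have $\log y\ge\chi-\frac12\log W-c$. Bounded overlap and Jensen's inequality therefore give
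$$\log\|y\|_p\ge\Big(\frac1p-\frac12\Big)\log W+\sum_i\pi_i\bar\chi(t_i)-c.$$
Since $\|f\|_p=V(o)^{1/p}$ and $W\ge e^{\beta R/2}V(o)$, we conclude from \eqref{3.7} that
$$\log\frac{\|y\|_p}{\|f\|_p}\ge\Big(\frac1p-\frac12\Big)\frac{\beta R}2-c\sqrt\delta\,R-\frac12\log R-c.$$
For small $\delta$ this tends to infinity with $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}] Sufficiency.

We recall the argument of \cite{St1}. For $z\notin\sigma(H_2)$,
$$\mathcal R(z)=\int_0^2e^{-\tau(H_2-z)}d\tau+e^{2z}e^{-H_2}\mathcal R(z)e^{-H_2}.$$
The first term is bounded in every $L_p$. For small $\gamma>0$, the operators $e^\phi\mathcal R(z)e^{-\phi}$ are uniformly bounded in $L_2$ over all bounded $\phi$ with $|\nabla\phi|\le\gamma$, by the same perturbation argument as on the line. The kernel of $e^{-H_2}$ is at most $ck_1$, and $\|e^{\gamma d(\cdot,x)}k_1(\cdot,x)\|_2\le cV(x)^{-1/2}$. Taking $\phi=\gamma\min\{d(\cdot,t),d(x,t)\}$, we see that the kernel of the second term is at most
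$$c\,(V(x)V(t))^{-1/2}e^{-\gamma d(x,t)}$$
in modulus. If $\beta=0$, then $V(x,R)\le c_\varepsilon e^{\varepsilon R}V(x)$ for all $\varepsilon>0$, and in particular $V(x)\le c_\varepsilon e^{\varepsilon d(x,t)}V(t)$. So this kernel passes Schur's test, and Lemma~\ref{L1}a) applies.
\end{proof}

Corollary~\ref{C1} follows by adding constants to $q$; the sufficiency proof gives equality of the full spectra.

\subsection*{Groups}
Here we look for elements whose spectral radius in $\ell_p$ exceeds their norm in $\ell_2$.

\begin{lem}\label{L4}
Let $\Gamma$ be a finitely generated group whose growth is not subexponential, and let $1\le p<2$. Then $\spr_p(a)>\|a\|_{2\to2}$ for some finitely supported $a$.
\end{lem}

\begin{proof}
By submultiplicativity, $\omega=\lim|S^n|^{1/n}>1$ and $|S^n|\ge\omega^n$ for all $n$. Fix an integer $k$ with $k/p>(k+1)/2$, and write $S^R=\{g_1,\dots,g_m\}$. For $Z=(z_{ij})$ as in Lemma~\ref{P6}, put
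$$a_Z=\sum_{i_1,\dots,i_k}z_{i_1i_2}z_{i_2i_3}\cdots z_{i_{k-1}i_k}\;g_{i_1}g_{i_2}\cdots g_{i_k}.$$
As an operator in $\ell_2(\Gamma)$, $a_Z=J^*D(ZD)^{k-1}J$. Here $Jy=(y,\dots,y)\in\ell_2(\Gamma)^m$, and $D=\operatorname{diag}(g_i)$ is unitary. Hence $\|a_Z\|_{2\to2}\le m\|Z\|^{k-1}$, and
\begin{equation}\label{3.8}
\E\log\|a_Z\|_{2\to2}\le\frac{k+1}2\log m+ck=\frac{k+1}2R\log\omega+o(R),\quad R\to\infty.
\end{equation}

For each $x\in S^{Rkn}$, the value $a_Z^n(x)$ is a nonempty sum of monomials in the $z_{ij}$, each with coefficient $1$. By Lemma~\ref{P6}, $\E\log|a_Z^n(x)|\ge0$. The inequality between the arithmetic and geometric means gives
$$\E\log\|a_Z^n\|_p\ge\frac1p\log|S^{Rkn}|\ge\frac{Rkn}p\log\omega.$$
Along $n=2^j$, the functions $n^{-1}\log\|a_Z^n\|_{p\to p}$ are bounded above and decrease to $\log\spr_p(a_Z)$. By monotone convergence,
$$\E\log\spr_p(a_Z)\ge\frac kpR\log\omega.$$
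For large $R$ this exceeds the right side of \eqref{3.8}, so some $a_Z$ has the required property.
\end{proof}

The next lemma is a simple form of the switching property of \cite{FHTV}.

\begin{lem}\label{L5}
Let $A$ be a finite subset of an ICC group. There is an element $u$ such that $AuA\cap A=\emptyset$ and the map $(x,y)\mapsto xuy$ is injective on $A\times A$.
\end{lem}

\begin{proof}
The first requirement excludes finitely many $u$. If $xuy=x_1uy_1$ with $(x,y)\ne(x_1,y_1)$, then $x_1^{-1}x\ne1$ and $u^{-1}(x_1^{-1}x)u=y_1y^{-1}$. This confines $u$ to one coset of the centralizer of $x_1^{-1}x$, which has infinite index. By Theorem~\ref{P5}, the excluded cosets do not cover the group.
\end{proof}

\begin{lem}\label{L6}
Let $\pi:\Gamma\to Q$ be a homomorphism onto an ICC group with amenable kernel, and let $1\le p<2$. Then $\spr_p(a)>2\ge\|a\|_{2\to2}$ for some $a\in\ell_1(\Gamma)$.
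\end{lem}

\begin{proof}
We first work in $Q$. Starting from $P_0=P_0'=1$, define
$$P_{j+1}=P_j+g_jP_j',\qquad P_{j+1}'=P_j-g_jP_j'.$$
Here $g_j\in Q$ is chosen to move the common support of $P_j$ and $P_j'$ off itself, which is possible because $Q$ is infinite. Then $P_m$ has $2^m$ nonzero coefficients, all equal to $\pm1$. The parallelogram law gives
$$\|P_my\|_2^2+\|P_m'y\|_2^2=2^{m+1}\|y\|_2^2.$$
So for large $m$ the element $b=2^{-(m+1)/2}g_mP_m$ satisfies
\begin{equation}\label{3.9}
\|b\|_{2\to2}\le1,\qquad\|b\|_p=2^{m/p-(m+1)/2}>36,\qquad1\notin\supp b.
\end{equation}

Consider words in an alphabet consisting of the elements of $\supp b$ and further letters $u_1,u_2,\dots$, which will stand for elements of $Q$. Give each letter from $\supp b$ the cost $1$, and the letter $u_j$ the cost $t_j$, where
$$C_0=1,\qquad t_j=2C_{j-1}+1,\qquad C_j=2C_{j-1}+t_j=2t_j-1.$$
The cost of a word is the sum of the costs of its letters. A word of cost at most $C_j$ contains no $u_i$ with $i>j$, and contains $u_j$ at most once.

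Let $A_j$ be the finite set of elements represented by words of cost at most $C_j$ in $\supp b,u_1,\dots,u_{j-1}$, the empty word included. Choose $u_j$ by Lemma~\ref{L5} for the set $A_j$. Put
$$F_0=b,\qquad F_j=2^{-j}F_{j-1}u_jF_{j-1},\qquad E_j=\supp F_j.$$
By induction $E_{j-1}\subset A_j$. Hence $E_j=E_{j-1}u_jE_{j-1}$ and $\|F_j\|_p=2^{-j}\|F_{j-1}\|_p^2$. Since $\sum j2^{-j}=2$, we get
\begin{equation}\label{3.10}
\|F_j\|_p\ge(\|b\|_p/4)^{2^j}.
\end{equation}

We claim that each $x\in E_j$ is represented by exactly one word of cost at most $C_j$, and that this word has cost $C_j$ and length $n_j=2^{j+1}-1$. For $j=0$ this follows from $1\notin\supp b$. Let $x=x'u_jx''$ with $x',x''\in E_{j-1}$. Since $x\notin A_j$, a word of cost at most $C_j$ representing $x$ contains $u_j$ exactly once. The parts before and after $u_j$ represent elements of $A_j$, so by injectivity they represent $x'$ and $x''$. By induction each part costs at least $C_{j-1}$, while together they cost at most $2C_{j-1}$. Thus they are the distinguished words for $x'$ and $x''$, and the claim follows.

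For $|z|=1$ put
$$a_z=zb+\sum_{j\ge1}2^{-j}z^{t_j}u_j\in\ell_1(Q).$$
By \eqref{3.9}, $\|a_z\|_{2\to2}\le2$. By the claim, the coefficient of $z^{C_j}$ in $a_z^{n_j}$ coincides with $F_j$ on $E_j$. Therefore
\begin{equation}\label{3.11}
\max_{|z|=1}\|a_z^{n_j}\|_p\ge\|F_j\|_p.
\end{equation}
Suppose that $\spr_p(a_z)\le2$ for all $z$. For each $z$ there is then $l$ with $\|a_z^l\|_{p\to p}<3^l$, and this inequality persists near $z$. By compactness, $\|a_z^n\|_{p\to p}\le c\,3^n$ for all $n$ and $z$. Together with \eqref{3.10} and \eqref{3.11}, this gives $(\|b\|_p/4)^{2^j}\le c\,9^{2^j}$ for all $j$, contrary to \eqref{3.9}. So $\spr_p(a_z)>2$ for some $z$.

Now lift the $g_j$ and $u_j$ to $\Gamma$, and define $a\in\ell_1(\Gamma)$ by the same formulas. The same computation gives $\|a\|_{2\to2}\le2$, and $\pi(a)=a_z$. It remains to recall the transference inequality
$$\|\pi(a')\|_{p\to p}\le\|a'\|_{p\to p},\qquad a'\in\ell_1(\Gamma),$$
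and to apply it to the powers of $a$. To prove it, fix a section $\varsigma:Q\to\Gamma$ and a F{\o}lner net $(F)$ in $\ker\pi$. The formula $(I_Fy)(\varsigma(x)n)=|F|^{-1/p}y(x)1_F(n)$ defines isometries $I_F:\ell_p(Q)\to\ell_p(\Gamma)$. For finitely supported $y$ and $g\in\Gamma$, we have $\|gI_Fy-I_F\pi(g)y\|_p\to0$. Hence $\|\pi(a')y\|_p=\lim\|a'I_Fy\|_p$, and the inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}] Necessity.

A self-adjoint element is invertible in $\ell_p$ if and only if it is invertible in $\ell_{p'}$, so we may assume $p<2$. Suppose that the growth condition fails. In case a), apply Lemma~\ref{L4}. In case b), do the same if the growth is not subexponential. Otherwise $\Gamma$ is amenable, and by Theorem~\ref{P5} it has an ICC quotient, so Lemma~\ref{L6} applies. In every case we obtain $a$ in the required class with $\spr_p(a)>\|a\|_{2\to2}$.

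Take $\lambda$ in the $\ell_p$-spectrum of $a$ with $|\lambda|=\spr_p(a)$, and put $b=\lambda-a$. Then $b$ is invertible in $\ell_2$ but not in $\ell_p$. The self-adjoint elements $b^*b$ and $bb^*$ are positive definite in $\ell_2$. They cannot both be invertible in $\ell_p$, since $b$ would then have a left and a right inverse. One of them gives an equation \eqref{1.6} without property $A(p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}] Sufficiency.

By Theorem~\ref{P4}, $(a-z)^{-1}\in\ell_1(\Gamma)$ for each $z$ outside the $\ell_2$-spectrum of $a$. Apply Lemma~\ref{L1}a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Theorem~\ref{P4} gives 3)$\Rightarrow$1), and 1)$\Rightarrow$2) is clear. Theorem~\ref{P4} also shows that finitely supported self-adjoint elements have real spectrum when the growth is subexponential.

For the converses, let $a=a^*$ be invertible in $\ell_2$ but not in $\ell_{3/2}$. We show that its spectrum in $\ell_1$ is not real. Otherwise, for small $\varepsilon>0$, the element $b=1-\varepsilon a^2$ has $\spr_1(b)\le1$ and $\spr_2(b)<1$. The Riesz--Thorin theorem, applied to the powers of $b$, gives $\spr_{3/2}(b)<1$. Then $a$ is invertible in $\ell_{3/2}$, a contradiction. The proof of Theorem~\ref{T3} supplies such an $a$ whenever the corresponding growth condition fails.

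Finally, Lemma~\ref{L6} with $\Gamma=Q$ supplies such an element in the same way for any ICC group $Q$. Symmetry passes from $\ell_1(\Gamma)$ to its quotient $\ell_1(Q)$, which proves the last assertion.
\end{proof}

\section{Additional assertions and examples}

\begin{example}\label{ex1}
Let $r(x)=\max\{1,|x|^\alpha\}$, $\alpha\ge0$, and let $1<p<\infty$, $p\ne2$.

If $\alpha<2$, then $d_1\sim d_2\sim|x|^{\alpha/2}$ at infinity. Hence $h_{n+1}/h_n\to1$ as $|n|\to\infty$, and \eqref{1.3} holds.

If $\alpha\ge2$, then $h\asymp|x|^{1-\alpha}$ and $1/(rh)\asymp1/|x|$ at infinity. So $|x_n|$ grows geometrically and $B_n\asymp|x_n|^{2-\alpha}$. For $\alpha>2$ we have $B_n\to0$, and \eqref{1.3} holds again. For $\alpha=2$ it fails.

Thus \eqref{1.1} has property $A(p)$ for all bounded real $q$ exactly when $\alpha\ne2$.
\end{example}

\begin{example}
Let $\Gamma$ be a group of intermediate growth, such as Grigorchuk's group. Every equation \eqref{1.6} of finite range has property $A(p)$ for all $p\in[1,\infty)$. Nevertheless, for each $p\ne2$ some equation with summable coefficients lacks it, and $\ell_1(\Gamma)$ is not symmetric.
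\end{example}

Theorem~\ref{T3} also applies to Sturm--Liouville equations with real periodic coefficients.

\begin{thm}
Let $\Gamma$ be a finitely generated group whose growth is not subexponential, and let $p\in[1,\infty)$, $p\ne2$. There is a locally finite metric graph on which $\Gamma$ acts with finitely many orbits of vertices and edges, and there are invariant real coefficients $r>0$, $q$, constant on each edge, with the following property. Equation \eqref{1.1} on the edges, with continuity and zero total flux at the vertices, is correctly solvable in $L_2$ but not in $L_p$.
\end{thm}

\begin{proof}
Take a finitely supported $a=a^*$ which is invertible in $\ell_2$ but not in $\ell_p$. Separating real and imaginary parts, we obtain a real symmetric $\Gamma$-invariant matrix $\mathcal A$ on $\Gamma\times\{1,2\}$ with the same properties. Join $v$ and $w$ by an edge $[0,1]$ when $\mathcal A_{vw}\ne0$. On this edge put
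$$r=|\mathcal A_{vw}|/\omega,\qquad q=-r\omega^2,$$
where $\omega=\pi/2$ if $\mathcal A_{vw}>0$ and $\omega=3\pi/2$ otherwise. For a loop take half of this $r$.

The Dirichlet problem on each edge is uniquely solvable. For $f=0$ its solution is $y(v)\cos\omega t+y(w)\sin\omega t/\sin\omega$, and the edge contributes $\mathcal A_{vw}y(w)$ to the outgoing flux at $v$. The vertex conditions therefore read $\mathcal Ay=\Psi f$, where $\Psi$ is a bounded map of $L_p$ onto $\ell_p$, and likewise of $L_2$ onto $\ell_2$. So in both spaces correct solvability is equivalent to the invertibility of $\mathcal A$.
\end{proof}

\end{document}
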